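\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mt}{\widetilde M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Nonpositive bisectional curvature]{Compact Hermitian manifolds with nonpositive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C55 (primary), 53C12, 32Q05 (secondary)}
\keywords{Hermitian manifold; Chern connection; bisectional curvature; Ricci kernel foliation}

\begin{abstract}
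A conjecture of Yau, proved by Wu--Zheng and Liu, describes the compact K\"ahler manifolds with nonpositive bisectional curvature. For Hermitian metrics and the Chern connection, the corresponding description was known when the first Ricci form vanishes identically or is nondegenerate somewhere. We determine the structure in general, in every dimension and with no K\"ahler assumption on the manifold. The universal cover is a principal Seifert bundle with a holomorphic connection, whose group is a complex Lie group and whose base is a K\"ahler--Einstein orbifold of negative scalar curvature. The manifold itself fibers over a canonically polarized orbifold, and the fibers are covered by the product of that group and a bounded symmetric domain. It follows that the manifold is balanced, and that its Kodaira dimension is either the Ricci rank or $-\infty$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

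A basic uniformization problem asks for the structure of compact complex manifolds whose bisectional curvature is nonpositive. For K\"ahler metrics the answer was predicted by Yau (see \cite{WZ}):

\vspace{0.3cm}

\noindent {\bf Conjecture (Yau).} {\em A compact K\"ahler manifold with nonpositive bisectional curvature has a finite cover which is a holomorphic and metric bundle of flat tori over a compact K\"ahler manifold with ample canonical bundle.}

\vspace{0.3cm}

Wu and Zheng \cite{WZ} proved this in 2002 for real analytic metrics, and Liu \cite{Liu} proved it in general in 2014. One consequence is that the Kodaira dimension equals the maximal rank of the Ricci tensor.

Now let $(M^n,g)$ be a compact connected Hermitian manifold, and let $R$ be the curvature of its Chern connection. We say that $g$ has {\em nonpositive bisectional curvature} if $R_{X\ol XY\ol Y}\leq 0$ for all vectors $X$, $Y$ of type $(1,0)$, that is, if the cotangent bundle is semipositive in the sense of Griffiths. The {\em Ricci rank} $r$ is the maximum over $M$ of the rank of the first Chern Ricci form. This class is much larger than the K\"ahler one. It contains every compact complex manifold with globally generated cotangent bundle, for instance every complex submanifold of a compact quotient of a complex Lie group. The Hermitian form of Yau's problem is the following.

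\vspace{0.3cm}

\noindent {\bf Question.} {\em What are the compact Hermitian manifolds with nonpositive bisectional curvature? Do they decompose into a Chern flat part and a canonically polarized part, and is the Kodaira dimension equal to $r$?}

\vspace{0.3cm}

The two extreme cases are known. If $r=0$ then $R=0$, and by Boothby's theorem \cite{Boothby} the universal cover is a complex Lie group. If $r=n$ then $K_M$ is ample, by a theorem of Man-Chun Lee \cite{Lee}, who also suggested studying the Ricci kernel in the Hermitian setting. Under the weaker hypothesis that the holomorphic sectional curvature has a sign, there has been much recent progress. When $M$ admits a K\"ahler metric, Tang \cite{Tang1} proved that $K_M$ is nef in the nonpositive case, and Wan \cite{Wan} that it is ample in the quasi-negative case. Qin and Tian \cite{QT} proved ampleness in the negative case for arbitrary $M$. As far as we know, no structure theorem was available for non-K\"ahler manifolds with $0<r<n$.

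In this article we answer the question for all $n$ and $r$. Write $\Mt$ for the universal cover of $M$ and $\Gamma$ for the deck group.

\vspace{0.3cm}

\noindent {\bf Theorem 1.} {\em Let $(M^n,g)$ be a compact Hermitian manifold with nonpositive bisectional curvature and Ricci rank $r$.
\begin{enumerate}
\item[(a)] A connected unimodular complex Lie group $G$ of dimension $n-r$, normalized by $\Gamma$, acts on $\Mt$ holomorphically, isometrically and properly, with finite stabilizers.
\item[(b)] The orbifold $N^r=\Mt/G$ carries a complete $\Gamma$-invariant K\"ahler--Einstein metric of negative scalar curvature.
\item[(c)] Let $\pi:\Mt\to N$ be the projection. There are $G$-invariant holomorphic $1$-forms $\theta^a$ on $\Mt$, and a Hermitian metric $h$ on $N$ with nonpositive bisectional curvature, such that
\begin{equation}\label{eq:form}
g=\pi^{\ast}h+|\theta^1|^2+\cdots+|\theta^{n-r}|^2.
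\end{equation}
\end{enumerate}
Conversely, every Hermitian metric of the form {\rm (\ref{eq:form})} has nonpositive bisectional curvature.}

\vspace{0.3cm}

The common kernel of the $\theta^a$ is a holomorphic connection on the principal Seifert bundle $\pi$. If $g$ is K\"ahler, the $\theta^a$ are closed and one recovers the splitting $\Mt={\mathbb C}^{n-r}\times N$. In general the metric does not split in this way, even locally. The next theorem describes $M$ itself.

\vspace{0.3cm}

\noindent {\bf Theorem 2.} {\em In the situation of Theorem 1, there are $\Gamma$-invariant holomorphic and isometric splittings
$$\Mt=D\times \Mt', \qquad N=D\times N', \qquad N'=\Mt'/G,$$
where $D$ is a Hermitian symmetric space of noncompact type or a point, with the following properties.
\begin{enumerate}
\item[(a)] The quotient $B=N'/\Gamma$ is a projective orbifold with ample orbifold canonical bundle.
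\item[(b)] The fibers of the induced map $\Phi:M\to B$ are the closures of the images of the $G$-orbits, and they are covered by $D\times G$. Away from the orbifold locus of $B$, the map $\Phi$ is a holomorphic fiber bundle.
\item[(c)] If $G$ is solvable, in particular if $n-r\leq 2$, then $D$ is a point.
\end{enumerate}}

\vspace{0.3cm}

\noindent {\bf Corollary 3.} {\em Let $(M^n,g)$ be as in Theorem 1.
\begin{enumerate}
\item[(a)] The Kodaira dimension of $M$ is $r$ or $-\infty$. In the first case $D$ is a point and $K_M$ is semi-ample.
\item[(b)] $M$ admits a balanced metric. If it admits a pluriclosed metric, then it admits a K\"ahler metric.
\end{enumerate}}

\vspace{0.3cm}

Part (b) confirms the conjecture of Fino and Vezzoni \cite{FV} for this class. When $D$ is a point, which is always so for $n\leq 3$, the manifold is a Seifert bundle of compact Chern flat manifolds over a canonically polarized base. The examples in the last section show that $D$ does occur from dimension four on, and that the value $-\infty$ occurs even when $D$ is a point. We make no claim that the orbifold points of $B$ can be removed by a finite cover of $M$, as they can in the K\"ahler case.

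The main difficulty is that a vector in the Ricci kernel annihilates $R$ only in its first two slots, and there is no K\"ahler symmetry to carry this over to the last two. We get around it by the method of Zhou and Zheng \cite{ZZ}, who showed that compact Hermitian threefolds with zero real bisectional curvature are Chern flat (see Tang \cite{Tang2} for all dimensions). They use the Bianchi identities to turn the curvature hypothesis into differential equations for the torsion $T$. They then carry out Boothby's Bochner computation for $|T|^2$ in a frame where the term without a sign drops out. Their frame is special to dimension three. We use instead a frame adapted to the Ricci kernel, and take the Laplacian only in the kernel directions. This gives the following statement, on which everything else rests.

\vspace{0.3cm}

\noindent {\bf Proposition 4.} {\em Let $(M^n,g)$ be as in Theorem 1. There is a nonsingular holomorphic foliation $\F$ of codimension $r$ on $M$ such that $R_{X\ol Y}=0$ and $\nabla_XT=\nabla_{\ol X}T=0$ for every $X\in\F$ and every $Y$.}

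\vspace{0.3cm}

Several other ideas are borrowed. The foliation comes from Lee's estimate along the second Ricci flow, which adapts work of Liu and of B\"ohm--Wilking. The use of the transposed Chern connection, both in the strong maximum principle and to produce a group action, is due to Ustinovskiy \cite{Ust} in the case of nonnegative curvature. Lemmas \ref{lem:abelian} and \ref{lem:split} are versions of theorems of Nadel \cite{Nadel} and Frankel \cite{Frankel}, which Touzet \cite{Touzet} and Claudon--Touzet \cite{CT} extended to transversely K\"ahler foliations. We include proofs because they are short in our setting. We also note that Ni \cite{Ni} found a local normal form resembling (\ref{eq:form}) under the different hypothesis $\nabla T=0$.

Section 2 fixes the notation and states the results we quote. Proposition 4 and Theorem 1 are proved in Section 3, and Theorem 2 and Corollary 3 in Section 4. Section 5 contains the examples.

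\vspace{0.3cm}

\section{Preliminaries}

Let $(M^n,g)$ be a Hermitian manifold with K\"ahler form $\omega$ and Chern connection $\nabla$. We write $TM$ for the holomorphic tangent bundle and $X,Y,Z$ for vectors of type $(1,0)$. When a holomorphic vector field $X$ is regarded as an infinitesimal transformation, we mean the real field $X+\ol X$. Under a unitary frame, put $T(e_i,e_k)=\sum_j T^j_{ik}e_j$ and
$$\gamma_{i\ol j}=-\sum_p R_{i\ol jp\ol p}, \qquad \rho^{(2)}_{i\ol j}=\sum_pR_{p\ol pi\ol j}.$$
We identify Hermitian forms with real $(1,1)$-forms. Thus $\gamma=\ddb\log\det g$ is minus the first Ricci form. With commas denoting covariant derivatives, the first Bianchi identity and the Ricci identity give (see \cite[\S 2]{ZZ})
\begin{eqnarray}
T^j_{ik,\ol s} & = & R_{k\ol si\ol j}-R_{i\ol sk\ol j}, \label{eq:B1}\\
T^j_{ik,\ol ss}-T^j_{ik,s\ol s} & = & \sum_p\big(T^p_{ik}R_{s\ol sp\ol j}-T^j_{pk}R_{s\ol si\ol p}-T^j_{ip}R_{s\ol sk\ol p}\big). \label{eq:C}
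\end{eqnarray}
The curvature of a holomorphic subbundle $E\subset TM$ is given by
\begin{equation}\label{eq:Gauss}
R^E_{Y\ol YX\ol X}=R_{Y\ol YX\ol X}-|(\nabla_YX)^{\perp}|^2, \qquad X\in E.
\end{equation}

The {\em transposed connection} $\widehat\nabla$ on $TM$ is defined by
\begin{equation}\label{eq:hat}
\widehat\nabla_YX=\nabla_YX-T(Y,X)=\nabla_XY-[X,Y], \qquad \widehat\nabla_{\ol Y}X=\nabla_{\ol Y}X.
\end{equation}
Its curvature has no $(0,2)$-part, and
\begin{equation}\label{eq:hatR}
\widehat R_{Y\ol Z}X=R_{X\ol Z}Y, \qquad \widehat R_{YZ}X=(\nabla_XT)(Y,Z).
\end{equation}
Indeed, in holomorphic coordinates its Christoffel symbols are $\widehat\Gamma^{\ell}_{ik}=\Gamma^{\ell}_{ki}$, so the first formula follows from $R_{i\ol jk}{}^{\ell}=-\partial_{\ol j}\Gamma^{\ell}_{ik}$. As $R$ has no $(2,0)$-part, we have $\partial_i\Gamma^{\ell}_{kj}=\partial_k\Gamma^{\ell}_{ij}+\Gamma^{\ell}_{kp}\Gamma^p_{ij}-\Gamma^{\ell}_{ip}\Gamma^p_{kj}$, with summation over $p$. Hence
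$$\partial_i\Gamma^{\ell}_{kj}-\partial_j\Gamma^{\ell}_{ki}+\Gamma^{\ell}_{pi}\Gamma^p_{kj}-\Gamma^{\ell}_{pj}\Gamma^p_{ki}
=\partial_kT^{\ell}_{ij}+\Gamma^{\ell}_{kp}T^p_{ij}-\Gamma^p_{ki}T^{\ell}_{pj}-\Gamma^p_{kj}T^{\ell}_{ip},$$
which is the second formula.

Next suppose that $M$ is compact, and let $g_t$ be the short time solution \cite{ST} of $\partial_tg_t=-\rho^{(2)}(g_t)$ with $g_0=g$. Lee \cite[\S 4]{Lee} proved that if $g$ has nonpositive bisectional curvature, then there are $t_0,C>0$ such that the curvature of $g_t$ satisfies
\begin{equation}\label{eq:Lee}
\gamma_t\geq 0, \qquad |R_{X\ol XY\ol Y}|\leq C\,\gamma_t(X,\ol X)\,|Y|^2 \qquad (0\leq t\leq t_0).
\end{equation}
By \cite[\S 3]{Lee}, with $\Delta=\frac12\sum_s(\nabla_s\nabla_{\ol s}+\nabla_{\ol s}\nabla_s)$ and summation over $p,q,s$,
\begin{eqnarray*}
(\partial_t\gamma)_{i\ol j} & = & \Delta\gamma_{i\ol j}+T^p_{si}\gamma_{p\ol j,\ol s}+\ol{T^q_{sj}}\gamma_{i\ol q,s}+T^p_{si}\ol{T^q_{sj}}\gamma_{p\ol q}\\
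& & +\,R_{i\ol jp\ol q}\gamma_{q\ol p}-\tfrac12\big(\rho^{(2)}_{i\ol p}\gamma_{p\ol j}+\gamma_{i\ol p}\rho^{(2)}_{p\ol j}\big).
\end{eqnarray*}
Let $\widehat\Delta$ be the Laplacian in which $\widehat\nabla$ acts on the two slots of $\gamma$. Since $\widehat\nabla_s\gamma_{i\ol j}=\gamma_{i\ol j,s}+T^p_{si}\gamma_{p\ol j}$, the equation takes the form
\begin{equation}\label{eq:evol}
(\partial_t\gamma-\widehat\Delta\gamma)(X,\ol X)=2\,\mathrm{Re}\,\gamma(AX,\ol X)+\sum_{p,q}R_{X\ol Xp\ol q}\gamma_{q\ol p}
\end{equation}
for a smooth time dependent endomorphism $A$ of $TM$.

We will use Bony's maximum principle \cite{Bony}; see also \cite{BS}. Let $E_0,E_1,\ldots,E_q$ be smooth vector fields, and let $F\geq0$ be a smooth function with $\sum_{a\geq1}E_a^2F+E_0F\leq CF$. Then the zero set of $F$ is invariant under the local flows of $E_1,\ldots,E_q$.

Finally, let $\beta$ be a closed semipositive $(1,1)$-form whose kernel is a holomorphic subbundle $\F\subset TM$. Then $\F$ is a foliation. Its leaves are locally the fibers of a holomorphic submersion, whose target we call a {\em local quotient}. Objects pulled back from the local quotients are called {\em basic}. The form $\beta$ is basic and is a K\"ahler metric on each local quotient, so we call it a {\em transverse K\"ahler form} for $\F$.

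\begin{lemma}\label{lem:Liouville}
Suppose that $M$ is compact and $\F$ has a transverse K\"ahler form. A smooth function on $M$ which is plurisubharmonic on each leaf is constant on each leaf.
\end{lemma}

\begin{proof}
The foliation is Riemannian, so the closures of its leaves form a partition of $M$ \cite[Chapter 5]{Molino}. On a given leaf closure the function attains its maximum at some point. It is then constant on the leaf through that point, and this leaf is dense in the given closure.
\end{proof}

\vspace{0.3cm}

\section{Proof of Theorem 1}

From now on $(M^n,g)$ is compact, with nonpositive bisectional curvature and Ricci rank $r$. We put $m=n-r$.

\begin{lemma}\label{lem:foliation}
There are a $\widehat\nabla$-parallel holomorphic foliation $\F$ of codimension $r$ and a smooth basic function $u$ on $M$ such that $\beta=\gamma+\ddb u$ is a transverse K\"ahler form for $\F$. Moreover $R_{X\ol Y}=R_{Y\ol X}=0$ for all $X\in\F$ and all $Y$.
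\end{lemma}

\begin{proof}
Consider the function $F(X,t)=\gamma_t(X,\ol X)\geq 0$ on $TM\times(0,t_0)$. Over a small connected open set, choose a real $g_t$-orthonormal frame $\varepsilon_1,\ldots,\varepsilon_{2n}$ depending smoothly on $t$. Let $E_a$ be the horizontal lift of $\varepsilon_a$ for the transposed connection of $g_t$, so that $E_aF=(\widehat\nabla_{\varepsilon_a}\gamma_t)(X,\ol X)$. In (\ref{eq:evol}), the term containing $A$ is a derivative of $F$ along a vertical vector field. The last term is bounded in absolute value by a constant times $F$, by (\ref{eq:Lee}). Therefore
$$\sum_{a=1}^{2n}E_a^2F+E_0F\leq C'F$$
for a smooth vector field $E_0$, which includes the time derivative. By Bony's principle, $\F_t=\ker\gamma_t$ is invariant under parallel transport along the integral curves of the $\varepsilon_a$. So for $0<t<t_0$ it is a subbundle, parallel for the transposed connection of $g_t$. It is holomorphic because the $(0,1)$-part of that connection is $\ol\partial$. Thus $\gamma_t$ is a transverse K\"ahler form for $\F_t$.

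For $0\leq s<t_0$ put $w=\log(\det g_s/\det g_t)$, so that $\gamma_s=\gamma_t+\ddb w$. Since $\gamma_s\geq0$, the function $w$ is plurisubharmonic on the leaves of $\F_t$. By Lemma \ref{lem:Liouville} it is constant on them, and so $\F_t\subset\ker\gamma_s$. It follows that $\F=\F_t$ does not depend on $t>0$ and lies in $\ker\gamma_0$. For $s=0$ we have $\gamma_0\geq\gamma_t$ at a minimum point of $w$, so the codimension of $\F$ is exactly $r$. Take $u=-w$ for $s=0$ and some fixed $t$. Letting $t\to0$ shows that $\F$ is parallel for the transposed connection of $g$.

For the metric $g$ and a unit vector $Z$, the Hermitian form $-R_{\,\cdot\,\ol{\,\cdot\,}Z\ol Z}$ lies between $0$ and $\gamma$. Its kernel therefore contains $\F$, and polarizing in $Z$ gives the last assertion.
\end{proof}

\vspace{0.3cm}

\noindent {\bf Proof of Proposition 4.} \ \ Let $e$ be a local unitary frame whose first $m$ vectors span $\F$, and let $f=\sum_{i,j,k}|T^j_{ik}|^2$, where $i,j,k$ run from $1$ to $n$. For each $s$ we have
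$$f_{,s\ol s}=\sum_{i,j,k}\big(|T^j_{ik,s}|^2+|T^j_{ik,\ol s}|^2\big)+P_s, \qquad
P_s=\sum_{i,j,k}\big(T^j_{ik,s\ol s}\,\ol{T^j_{ik}}+T^j_{ik}\,\ol{T^j_{ik,\ol ss}}\big).$$
Suppose $s\leq m$. By (\ref{eq:B1}) and Lemma \ref{lem:foliation}, we have $T^j_{ik,\ol s}=0$. Since $\F$ is holomorphic, $\nabla_{e_s}\ol e_s$ lies in $\ol\F$, so differentiating gives $T^j_{ik,\ol ss}=0$. By (\ref{eq:C}) and Lemma \ref{lem:foliation} again, $T^j_{ik,s\ol s}=0$. Thus $P_s=0$ and
$$f_{,s\ol s}=\sum_{i,j,k}|T^j_{ik,s}|^2.$$
Here $e_s$ can be any unit vector of $\F$, so $f$ is plurisubharmonic on the leaves. By Lemma \ref{lem:Liouville} it is constant on them, hence $T^j_{ik,s}=0$. \qed

\vspace{0.3cm}

By Proposition 4 and (\ref{eq:hatR}), the connection $\widehat\nabla$ is flat on $\F$. Let $\fg$ be the space of $\widehat\nabla$-parallel sections of $\F$ over $\Mt$. It has complex dimension $m$, consists of holomorphic vector fields, and spans $\F$ at every point. By (\ref{eq:hat}), the Lie derivative of any tensor along $X\in\fg$ is
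\begin{equation}\label{eq:Lie}
L_X=\nabla_X.
\end{equation}
So the elements of $\fg$ are Killing fields, and they are complete because $\Mt$ is. They preserve $\F$ and $\widehat\nabla$, hence $\fg$ is a complex Lie algebra.

Let $\mathcal A$ be the group of holomorphic isometries of $\Mt$ which preserve $\F$. It is a Lie group acting properly, it contains $\Gamma$, and it preserves $\fg$. Let $G$ be its connected normal subgroup with Lie algebra $\fg$. This is a complex Lie group acting holomorphically, and its orbits are the leaves. We do not yet know that it is closed.

The group now gives us control of the last two slots of $R$. For a transverse K\"ahler form $\beta$ on $M$, let $\mu=\omega^m\wedge\beta^r$, which is a volume form on $M$. For a local basic function $\psi$, let $\Delta_{\beta}\psi$ be its Riemannian Laplacian on the local quotient, and let $W_{\psi}$ be the lift of its $\beta$-gradient which is orthogonal to the leaves.

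\begin{lemma}\label{lem:flat}
The algebra $\fg$ is unimodular, and $\F$ is parallel and flat for the Chern connection. For every transverse K\"ahler form $\beta$ on $M$ and every local basic function $\psi$,
\begin{equation}\label{eq:div}
\dv_{\mu}W_{\psi}=\Delta_{\beta}\psi.
\end{equation}
\end{lemma}

\begin{proof}
Take a basis $X_1,\ldots,X_m$ of $\fg$ and put $\phi=\log|X_1\wedge\cdots\wedge X_m|^2$. An element of $\mathcal A$ changes $\phi$ by a constant, so $d\phi$ is invariant under $G$ and $\Gamma$. By (\ref{eq:Lie}), $X\phi=\tr\ad_X$ for $X\in\fg$. By (\ref{eq:Gauss}),
\begin{equation}\label{eq:phi}
\phi_{,Y\ol Y}=\sum_{a=1}^m\big(|(\nabla_Ye_a)^{\perp}|^2-R_{Y\ol Ya\ol a}\big)\geq0.
\end{equation}
The contraction of $\mu$ with $X_1,\ol X_1,\ldots,X_m,\ol X_m$ is a nonzero constant times $e^{\phi}\beta^r$. If a vector field $W$ commutes with all $X_a$ and $\ol X_a$, applying $L_W$ to this identity gives
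\begin{equation}\label{eq:div0}
(\dv_{\mu}W)\,\beta^r=(W\phi)\,\beta^r+L_W\beta^r.
\end{equation}

First let $W$ be the component of the $g$-gradient of $\phi$ tangent to the leaves. It is invariant under $G$ and $\Gamma$, and $L_W\beta=0$. So $\dv_{\mu}W=|W|^2$, and integration over $M$ gives $W=0$. Hence $\fg$ is unimodular and $\phi$ is basic.

For any local basic function $\psi$, the field $W_{\psi}$ commutes with the $X_a$ and $\ol X_a$. The field $W_{\phi}$ descends to $M$, and (\ref{eq:div0}) gives $\dv_{\mu}W_{\phi}=|d\phi|_{\beta}^2+\Delta_{\beta}\phi$. Both terms are nonnegative, so integration shows that $\phi$ is constant. Now (\ref{eq:div}) follows from (\ref{eq:div0}). Also every term in (\ref{eq:phi}) vanishes, for every unitary frame of $\F$, which says that $\F$ is parallel and flat.
\end{proof}

The orthogonal complement $\Hc=\F^{\perp}$ is parallel as well, hence holomorphic. Let $\theta^1,\ldots,\theta^m$ be a parallel unitary coframe of $\F$ over $\Mt$, extended by zero on $\Hc$. These forms are holomorphic, and they are $G$-invariant by (\ref{eq:Lie}). The group $\mathcal A$ acts on their span by unitary matrices. The tensor $h=g-\sum_a|\theta^a|^2$ is $G$-invariant with kernel $\F$, so it is a Hermitian metric on the local quotients. Their tangent bundles pull back to the parallel summand $\Hc$, so $h$ has nonpositive bisectional curvature. Moreover $\gamma=\ddb\log\det h$.

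The next lemma is a transverse Aubin--Yau theorem, compare \cite{EK}.

\begin{lemma}\label{lem:KE}
There is a transverse K\"ahler form on $M$ whose Ricci form on the local quotients is its own negative.
\end{lemma}

\begin{proof}
Let $\beta$ and $u$ be as in Lemma \ref{lem:foliation}. Put
\begin{equation}\label{eq:omega1}
\omega_1=\beta+\sqrt{-1}\sum_a\theta^a\wedge\ol{\theta^a}
\end{equation}
and $b=u+\log(\det h/\det\beta)$. Both are defined on $M$ and are $G$-invariant on $\Mt$. Cherrier's theorem \cite{Cherrier}, which holds for any Hermitian form $\omega_1$ and smooth function $b$ on a compact complex manifold, gives a smooth function $v$ on $M$ with
$$\omega_v=\omega_1+\ddb v>0, \qquad \omega_v^n=e^{v+b}\omega_1^n.$$
For $a\in G$, the bounded function $w=v\circ a-v$ on $\Mt$ satisfies $(\omega_v+\ddb w)^n=e^w\omega_v^n$. Hence $w\leq\tr_{\omega_v}\ddb w$. Since $\Mt$ is complete with bounded curvature, Omori's principle \cite{Omori} gives a sequence of points along which $w\to\sup w$, $|dw|\to0$, and the Riemannian Hessian of $w$ is at most $o(1)g$. The complex Hessian differs from the $(1,1)$-part of the Riemannian one by $O(|dw|)$, so $\sup w\leq0$.

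This holds for all $a\in G$, so $v$ is $G$-invariant. Then $\beta_v=\beta+\ddb v$ is a transverse K\"ahler form with $\det\beta_v=e^{u+v}\det h$. Applying $\ddb\log$ gives $\ddb\log\det\beta_v=\beta_v$.
\end{proof}

From now on $\beta$ denotes this Einstein form. A {\em transverse Killing field} is a basic holomorphic section of $T\Mt/\F$ which is Killing for $\beta$ on the local quotients.

\begin{lemma}\label{lem:abelian}
Every finite dimensional $\Gamma$-invariant abelian real Lie algebra $\fa$ of transverse Killing fields is zero.
\end{lemma}

\begin{proof}
Suppose that $Z_1,\ldots,Z_d$ is a real basis of $\fa$ with $d\geq1$. We first show, working on the local quotients, that $\sigma=Z_1\wedge\cdots\wedge Z_d$ is not identically zero.

Let $p$ be a point at which the real span $\fa(p)$ has maximal dimension, and suppose that $\xi\in\fa$ vanishes at $p$. Near $p$ we can write $\xi=\sum f_b\xi_b$, where the $\xi_b\in\fa$ are pointwise independent over ${\mathbb R}$ and $f_b(p)=0$. So the derivative of $\xi$ at $p$ takes values in $\fa(p)$. It vanishes on $\fa(p)$ because $\fa$ is abelian. Being skew-symmetric with square zero, it is zero, and thus $\xi=0$. Hence the $Z_a(p)$ are independent over ${\mathbb R}$.

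For $Z\in\fa$, the function $\dv Z=\sum_i(\partial_iZ^i+Z^i\partial_i\log\det\beta)$ is purely imaginary. The Einstein equation gives $\ol Y(\dv Z)=\beta(Z,\ol Y)$. Any $Z'\in\fa$ preserves $Z$ and $\beta$, so
$$0=(Z'+\ol{Z'})(\dv Z)=\beta(Z,\ol{Z'})-\ol{\beta(Z,\ol{Z'})}.$$
The Hermitian Gram matrix of the $Z_a$ is therefore real. So the $Z_a(p)$ are independent over ${\mathbb C}$, and $\sigma(p)\neq0$.

Put $\psi=\log|\sigma|^2_{\beta}$. On the local quotients it is the sum of a plurisubharmonic function and a smooth one, so its gradient is locally integrable. By the Bochner formula and the Einstein equation, $\Delta_{\beta}\psi$ is bounded below by a positive constant in the sense of distributions. Since $\Gamma$ acts linearly on $\fa$, it changes $\psi$ by constants, so $W_{\psi}$ is an integrable vector field on $M$. By mollifying on the local quotients, (\ref{eq:div}) holds for $\psi$ in the sense of distributions. Pairing it with the function $1$ on $M$ gives a contradiction.
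\end{proof}

\vspace{0.3cm}

\noindent {\bf Proof of Theorem 1.} \ \ Let $\fg_1$ be the Lie algebra of the closure of $G$ in $\mathcal A$. It is $\Gamma$-invariant, and it preserves $\beta$ and each $\theta^a$. As for the closure of any connected Lie subgroup, $[\fg_1,\fg_1]\subset\fg$. So $\fg_1$ induces an abelian algebra of transverse Killing fields, and by Lemma \ref{lem:abelian} every $\xi\in\fg_1$ is tangent to $\F$.

After subtracting an element of $\fg$, we may assume that $\xi$ vanishes at a point $p$. Its flow fixes the $\theta^a$ and the differentials of the basic functions, and these span the cotangent space at $p$. An isometry is determined by its $1$-jet, so $\xi=0$. Hence $\fg_1=\fg$ and $G$ is closed.

Thus $G$ acts properly. Its stabilizers are compact and discrete, hence finite, and this proves (a). The quotient $N=\Mt/G$ is a complex orbifold whose uniformizing charts are local quotients of $\F$. The metrics $\beta$ and $h$ descend to $N$, and they are complete because $\Gamma$ preserves them and acts cocompactly. This proves (b) and (c).

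Conversely, if $g$ has the form (\ref{eq:form}), then $(d\pi,\theta^1,\ldots,\theta^m)$ is a holomorphic isometry of $T\Mt$ onto the orthogonal sum of $\pi^{\ast}(TN,h)$ and a trivial flat bundle. So $R$ is the pull-back of the curvature of $h$. \qed

\vspace{0.3cm}

\section{Proofs of Theorem 2 and Corollary 3}

Local statements about $N$ are understood in the uniformizing charts. Let $\widehat G$ be the closure of $\Gamma G$ in $\mathcal A$, with Lie algebra $\widehat\fg$. Let $\ol\Gamma$ be the quotient of $\widehat G$ by the kernel of its action on $N$. This is a Lie group which acts properly and effectively on $N$ and preserves $h$ and $\beta$. The image of $\Gamma$ is dense in it. Let $S$ be its identity component and $\fs$ its Lie algebra.

We will use the following vanishing statement:
\begin{itemize}
\item[$(\ast)$] {\em If $\sigma_1,\ldots,\sigma_q$ are holomorphic sections of $TN^{\otimes d}$, $d\geq1$, and $\sum|\sigma_j|^2_{\beta}$ is $\Gamma$-invariant, then all $\sigma_j$ vanish.}
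\end{itemize}
Indeed the sum attains its maximum, while $\tr_{\beta}\ddb|\sigma_j|_{\beta}^2\geq d\,|\sigma_j|_{\beta}^2$ by the Einstein equation.

The algebra $\fs$ is semisimple, since otherwise the last nonzero term in the derived series of its radical would contradict Lemma \ref{lem:abelian}. It has no compact factor, by $(\ast)$ applied to a basis of the sum of its compact factors which is orthonormal for minus the Killing form.

\begin{lemma}\label{lem:split}
There is a biholomorphism $N=D\times N'$ under which both $h$ and $\beta$ are product metrics. Here $D$ is a Hermitian symmetric space of noncompact type or a point, and the $S$-orbits are the sets $D\times\{y\}$.
\end{lemma}

\begin{proof}
Fix $x\in N$. Let $\fq$ be the kernel of the complex linear evaluation map $\fs_{\mathbb C}\to T_xN$, which is a complex subalgebra. Using the Killing form, regard the transpose of the evaluation map as a map $\nu:T_x^{\ast}N\to\fs_{\mathbb C}$. Its image is $\fq^{\perp}$. As $x$ varies, the polynomial $\alpha\mapsto\tr(\ad\nu(\alpha))^d$ defines a $\Gamma$-invariant holomorphic section of the $d$-th symmetric power of $TN$. By $(\ast)$ it vanishes for every $d\geq1$.

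Thus $\fq^{\perp}$ is isotropic and consists of nilpotent elements. In particular it lies in $\fq$, and it is an ideal of $\fq$ by invariance of the Killing form. By Engel's theorem it is nilpotent, so it lies in the nilradical of a Borel subalgebra. Taking orthogonal complements, we see that $\fq$ contains that Borel subalgebra.

The stabilizer $S_x$ is compact, so the Killing form is negative definite on its Lie algebra $\fk_x$. The complexification of $\fk_x$ is $\fq\cap\ol\fq$. The subspace $\fq^{\perp}\cap\ol\fq^{\perp}$ of $\fq\cap\ol\fq$ is isotropic and stable under conjugation, so it is zero. Hence $\fq+\ol\fq=\fs_{\mathbb C}$. This gives $\dim_{\mathbb R}\fs/\fk_x=2\dim_{\mathbb C}\fs_{\mathbb C}/\fq$, which means that the orbit of $x$ is complex.

Any two Borel subalgebras contain a common Cartan subalgebra, so $\fk_x$ has full rank and contains a Cartan subalgebra $\mathfrak t$ of $\fs$. Choose a Cartan decomposition $\fs=\fk\oplus\fp$ with $\fk_x\subset\fk$. Suppose that some root $\alpha$ of $(\fk,\mathfrak t)$ is not a root of $\fk_x$. Conjugation exchanges the root spaces of $\alpha$ and $-\alpha$, so exactly one of them lies in $\fq$. The orbit of $x$ under the corresponding $SU(2)$ is then an immersed holomorphic sphere. By (\ref{eq:Gauss}), $h$ induces on this sphere a metric of nonpositive curvature, which contradicts the Gauss--Bonnet theorem. Therefore $\fk_x=\fk$.

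The connected subgroup $K\subset S$ with Lie algebra $\fk$ is the normalizer of $\fk$, so $S_x=K$. Since $x$ was arbitrary, all stabilizers are conjugate to $K$. Put $D=S/K$, and let $N'$ be the fixed set of $K$. Then
$$D\times N'\longrightarrow N, \qquad (aK,y)\longmapsto ay,$$
is a bijection. In a chart at $y\in N'$, the set $N'$ is the zero set of $\fk$. This is a complex submanifold whose tangent space consists of the $\fk$-fixed vectors. All orbits have the same dimension, so as in Lemma \ref{lem:abelian}, the derivative at $y$ of any $\xi\in\fk$ takes values in the tangent space $\fp$ of the orbit. Being skew-symmetric, it kills $\fp^{\perp}$. As $\fp$ has no nonzero fixed vector, we get $T_yN=\fp\oplus T_yN'$. The local groups of $N$ commute with $\fs$, so they act only on the second factor. Hence the bijection is a diffeomorphism of orbifolds.

There are only finitely many $K$-invariant complex structures on $\fp$, so the one induced from $T_yN$ does not depend on $y$. It makes $D$ a Hermitian symmetric space and the bijection a biholomorphism.

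Let $D_j$ be the irreducible factors of $D$, with invariant metrics $g_j$. By Schur's lemma, any $S$-invariant Hermitian metric on $N$ is the sum of a metric on $N'$ and of $\sum f_jg_j$, for positive functions $f_j$ on $N'$. For $\beta$ these functions are constant because $d\beta=0$, and we scale the $g_j$ so that they equal $1$. For $h$, the sum $\sum f_j$ is then $\Gamma$-invariant. Each $f_j$ is the squared norm of a holomorphic section of $TN|_{N'}$, so the curvature hypothesis gives
$$\ddb f_j\geq f_j^{-1}\sqrt{-1}\,\partial f_j\wedge\ol\partial f_j.$$
By the maximum principle $\sum f_j$ is constant, and then the same inequality shows that each $f_j$ is constant.
\end{proof}

Write $\Hc=\mathcal D\oplus\Hc'$ for the corresponding decomposition of $\Hc\cong\pi^{\ast}TN$.

\begin{lemma}\label{lem:rotation}
For each $p\in\Mt$ there is a one-parameter subgroup of $\widehat G$ which fixes $p$ and every $\theta^a$, acts on $\mathcal D_p$ by $e^{\sqrt{-1}t}$, and acts trivially on $\F_p\oplus\Hc'_p$.
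\end{lemma}

\begin{proof}
By Levi's theorem, the surjection $\widehat\fg\to\fs$ splits. The lifted copy of $\fs$ acts unitarily on the span of the $\theta^a$, hence trivially, as it has no compact factor. Take the element of $\fk_{\pi(p)}$ which acts on the tangent space of $D$ as its complex structure. Lift it, and subtract an element of $\fg$ so that the result vanishes at $p$. Its flow has the required action on $\Hc_p$. It fixes the $\theta^a$, so it is trivial on $\F_p$.
\end{proof}

\vspace{0.3cm}

\noindent {\bf Proof of Theorem 2.} \ \ The forms $d\theta^a$ have type $(2,0)$ and are invariant under the rotations of Lemma \ref{lem:rotation}. Hence $d\theta^a(Z,\cdot)=0$ for all $Z\in\mathcal D$. The holomorphic distribution $\mathcal D$ is the common kernel of the $\theta^a$ and the differential of $\Mt\to N'$. So it is integrable, and both the $\theta^a$ and the pull-back of the metric of $N'$ are basic for it. Its orthogonal complement is tangent to the fibers of $\Mt\to D$. By (\ref{eq:form}), $g$ is locally a product with respect to these two holomorphic foliations. The de Rham theorem now gives $\Mt=D\times\Mt'$. The splittings are $\Gamma$-invariant because $\Gamma$ normalizes $S$.

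The discrete group $\ol\Gamma/S$ acts properly on $N'=N/S$, and $\Gamma$ maps onto it by density. So $B=N'/\Gamma$ is a compact orbifold with a K\"ahler--Einstein metric of negative scalar curvature. By Baily's theorem \cite{Baily}, a positive orbifold line bundle on a compact complex orbifold has a power which embeds the underlying space in projective space. This gives (a).

The fibers of $\Phi$ are the images of the orbits $\widehat Gp$, and $\widehat Gp$ is the closure of $\Gamma Gp$ because the action is proper. A component of such an orbit is the product of $D$ and a $G$-orbit in $\Mt'$. Away from the orbifold locus, $\Phi$ is a proper submersion, and local holomorphic vector fields on $B$ lift to holomorphic sections of $\Hc'$. Their flows trivialize $\Phi$ locally. This gives (b).

For (c) we use Auslander's theorem \cite[Theorem 8.24]{Rag}: if $G$ is a closed connected solvable normal subgroup of a Lie group $\mathcal A$, and $\Gamma\subset\mathcal A$ is discrete, then the closure of the image of $\Gamma$ in $\mathcal A/G$ has solvable identity component. So if $G$ is solvable, then $S$ is both solvable and semisimple, hence trivial. \qed

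\vspace{0.3cm}

\noindent {\bf Proof of Corollary 3.} \ \ (a) Suppose that $\sigma$ is a nonzero holomorphic section of $K_M^q$ for some $q\geq 1$. The bundle $K_M$ is flat along the leaves, so $(|\sigma|^2)_{,X\ol X}=|\nabla_X\sigma|^2$ for $X\in\F$. By Lemma \ref{lem:Liouville} and (\ref{eq:Lie}), the lift of $\sigma$ is invariant under $G$, and therefore under $\widehat G$. Lemma \ref{lem:rotation}, applied at a point where $\sigma\neq0$, shows that $\mathcal D=0$.

Thus $\ol\Gamma$ is discrete and is the image of $\Gamma$. The group $\Gamma$ acts on $\Theta=\theta^1\wedge\cdots\wedge\theta^m$ by a unitary character $\delta$. We have $\sigma=\pi^{\ast}\sigma_N\otimes\Theta^q$ for a section $\sigma_N$ of $K_N^q$, so $\delta^q$ is trivial on the kernel of $\Gamma\to\ol\Gamma$. Hence $K_M^q=\Phi^{\ast}(K_B^q\otimes L)$ for a flat unitary orbifold line bundle $L$ on $B$. The bundle $K_B^q\otimes L$ is positive. By Baily's theorem, $K_M$ is semi-ample and its Iitaka dimension is $\dim B=r$.

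(b) We may assume $n\geq2$. We apply the familiar Stokes argument for holomorphic forms to the metric $\omega_1$ of (\ref{eq:omega1}). At a given point write $\beta=\sqrt{-1}\sum_j\varphi^j\wedge\ol{\varphi^j}$, and for increasing multi-indices put $\psi_{IJ}=d\theta^I\wedge\varphi^J$. Since $\beta$ is closed and the $\theta^a$ are holomorphic,
$$\ddb\,\omega_1^q=q!\sum_{|I|+|J|=q}(\sqrt{-1})^{(q+1)^2}\,\psi_{IJ}\wedge\ol{\psi_{IJ}}.$$
For $q=n-1$, integration over $M$ gives $\psi_{IJ}=0$ whenever $|I|+|J|=n-1$. The form $\partial\omega_1^{n-1}$ is a linear combination of the corresponding forms $\psi_{IJ}\wedge\ol{\theta^I\wedge\varphi^J}$, so $\omega_1$ is balanced.

If $M$ has a pluriclosed metric, take $q=n-2$, wedge with its K\"ahler form and integrate. This gives $\psi_{IJ}=0$ for $|I|+|J|=n-2$ as well. For all such $I$ and $J$ we then have
$$d\theta^a\wedge\theta^I\wedge\varphi^J=d(\theta^a\wedge\theta^I)\wedge\varphi^J+\theta^a\wedge\psi_{IJ}=0.$$
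Hence $d\theta^a=0$ and $\omega_1$ is K\"ahler. \qed

\vspace{0.3cm}

\section{Examples}

Three features of the K\"ahler case fail for Hermitian metrics: the local splitting along the Ricci kernel, the compactness of its leaves, and the existence of pluricanonical sections.

\vspace{0.3cm}

\noindent {\bf Example 1.} Let $E={\mathbb C}/{\mathbb Z}[\sqrt{-1}]$, and let $I\to E^2$ be the Iwasawa manifold with its holomorphic coframe $dx$, $dy$, $\theta=dz-x\,dy$. Let $Y\subset E^3$ be a smooth ample surface with the metric $h$ induced by the flat one. Let $M^3$ be the preimage of $Y$ in $I\times E$, with the metric $h+|\theta|^2$. The bisectional curvature is nonpositive, and $r=2$ because $K_Y^2>0$. Since $Y$ maps onto $E^2$, the form $d\theta=-dx\wedge dy$ does not vanish identically on $\ker\theta$. So $\Hc$ is not integrable, and $M$ has no K\"ahler metric.

\vspace{0.3cm}

\noindent {\bf Example 2.} Let $\Gamma$ be a torsion-free irreducible cocompact lattice in $SL_2({\mathbb R})\times SL_2({\mathbb C})$. Such lattices come from quaternion division algebras over a cubic field with one real place, split at that place. Let ${\mathbb H}$ be the hyperbolic plane and give $SL_2({\mathbb C})$ a left invariant Hermitian metric. Then $M^4=\Gamma\backslash({\mathbb H}\times SL_2({\mathbb C}))$ has nonpositive bisectional curvature and $r=1$. The projection of $\Gamma$ to $SL_2({\mathbb R})$ is dense. So every leaf is dense, $D={\mathbb H}$, and $B$ is a point.

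\vspace{0.3cm}

\noindent {\bf Example 3.} There is a complex $2$-torus $V$ with an automorphism $A=\mathrm{diag}(\lambda_1,\lambda_2)$ whose determinant is not a root of unity. Following Magn\'usson \cite{Mag} (see also \cite{Tos}), let $M^3$ be the quotient of ${\mathbb C}\times V$ by $(z,w)\mapsto(z+1,Aw)$ and $(z,w)\mapsto(z+\sqrt{-1},w)$. These maps multiply the holomorphic forms $dz$ and $|\lambda_j|^{-z}dw_j$ by constants of modulus one. So these forms are a unitary coframe for a Chern flat metric on $M$. A pluricanonical section would be parallel, hence a constant multiple of a power of $dz\wedge dw_1\wedge dw_2$, and no such power is invariant. The product of $M$ with $r$ compact hyperbolic curves thus has Ricci rank $r$, compact leaves, and Kodaira dimension $-\infty$.

\vspace{0.3cm}

\end{document}
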